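# Finitely Dependent Markov Chains and Block Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *block factor* is obtained by applying a fixed local rule to an i.i.d. sequence. Block factors are finitely dependent, but the converse fails, even for hidden Markov processes. We prove that the converse holds for every finite-state Markov chain. The proof factors the chain into parallel and sequential compositions of kernels, written in the notation of Bao, Docherty, Hsu and Silva. For a fixed dependence range and $n$ states, our rule has radius $O(\log^* n)$. Using signed kernels, we construct 1-dependent chains for which this order is optimal. Their limit is a 1-dependent Markov chain on an uncountable space that carries a proper coloring of $\mathbb Z$ and is not a block factor. Finally, we show that arbitrarily small noise turns every finitely dependent hidden Markov process into a block factor.

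## I. Introduction

The relation between finite dependence and local sampling has been studied since the work of Ibragimov and Linnik [10]. A stationary process is *finitely dependent* if sufficiently distant parts of it are independent. It is a *block factor* if it can be sampled by letting every site draw private randomness, look a bounded distance around itself, and run the same program. The second property implies the first, and one may ask when the first implies the second.

Aaronson, Gilat, Keane and de Valk [2] found 1-dependent processes that no rule reading two adjacent sites can produce. Aaronson, Gilat and Keane [1] then turned to Markov chains. They showed that two sites suffice for 1-dependent chains with at most four states, but not for some chain with five. Burton, Goulet and Meester [6] found a 1-dependent *hidden* Markov process for which no window suffices, and Holroyd and Liggett [8] later found finitely dependent proper colorings, which are never block factors. These results leave open the basic case:

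> *Is every finitely dependent finite-state Markov chain a block factor?*

We know of no earlier answer. In this paper we show that the answer is yes, and we determine the order of the window that is needed.

Our notation for composing kernels comes from the semantics of the logic DIBI, due to Bao, Docherty, Hsu and Silva [3]. They express conditional independence as a factorization of input-preserving kernels into sequential and parallel parts, and observe that the same factorizations make sense when probabilities are replaced by supports. They suggest real vector spaces as a further setting. We read a factorization as a parallel sampling algorithm, and all three kinds of kernel also appear here. Probabilistic kernels describe the sampler. Supports provide a way out when symmetry breaking fails. Signed kernels provide the cancellations behind our two applications.

Section II outlines the arguments. Section III sets up factorizations and a symmetry-breaking lemma, and Section IV proves the main theorem. Section V gives the matching lower bound and the Markov coloring. Section VI treats hidden Markov processes. Complete proofs of the statements that are only sketched appear in the appendix.

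## II. Overview of the contributions

***Sampling by factorization.*** Consider the stationary chain with transition matrix

$$P=\begin{pmatrix}1/2&1/2&0\\ 1/6&1/6&2/3\\ 1/3&1/3&1/3\end{pmatrix}.$$

Every entry of $P^2$ is $1/3$, so the even sites are independent. Given the even sites, the odd sites are conditionally independent. We can therefore sample all even sites in parallel, and then all odd sites in parallel.

This is not a block factor, because a site cannot tell whether it is even. Any set of sites with gaps between 2 and some bound would serve equally well. However, a Ramsey argument shows that no block factor produces such a set. Every local attempt fails on arbitrarily long stretches, with tiny but positive probability, and an exact sampler must do something on those stretches.

***Absorbing the failures.*** We arrange that failures occur only inside long runs of heads in an i.i.d. sequence of biased coins. The support of $P$ always contains a loop, together with a route from every state to that loop. During a long run of heads we steer the chain into the loop, where its value is constant and no symmetry needs breaking. On tails we compensate, so that the average transition is exactly $P$. Steering starts only after a waiting period, which keeps the conditioned chain finitely dependent. The result is Theorem IV.4.

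***A matching lower bound.*** The matrix with zero diagonal and ones elsewhere turns out to be a sum of ten square-zero matrices with entries in $\{0,\pm1\}$, for arbitrarily large sizes. Composing these in parallel with kernels on 81 colors gives 1-dependent chains with $n$ states whose adjacent colors agree with probability $1/n$. Such chains need radius $\Omega(\log^* n)$.

***Hidden Markov processes.*** The hidden chain of a finitely dependent process may have long-range memory that never reaches the output. When the output is noisy, we cancel this memory with a signed kernel while keeping all probabilities nonnegative. Thus the example of [6] does not survive any amount of noise.

## III. Kernels, Cuts and Markers

### A. Processes and factors

All processes are indexed by $\mathbb Z$. A stationary process $X$ is *$k$-dependent* if $(X_t)_{t\le0}$ is independent of $(X_t)_{t>k}$.

**Definition III.1 (Block factor).** A process $Y$ is a *radius-$r$ factor* of $W$ if $Y_t=f(W_{t-r},\dots,W_{t+r})$ for a fixed measurable $f$. A *block factor* is a process with the law of a finite-radius factor of an i.i.d. sequence.

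A radius-$r$ factor of an i.i.d. sequence is $2r$-dependent. We write $\log^* n$ for the number of applications of $\log_2$ needed to bring $n$ to at most 1, and $[\,\cdot\,]$ for an indicator.

### B. Factoring a chain at its cuts

We recall the two operations of [3]. An *input-preserving kernel* takes values for some variables and returns a distribution on a larger set of variables, leaving the inputs unchanged. The sequential composition $f\odot g$ runs $f$ and then $g$. The parallel composition $f\oplus g$ runs both independently, and is defined when their outputs overlap only in shared inputs. A factorization $f\odot(g\oplus h)$ expresses that the outputs of $g$ and $h$ are independent given the output of $f$.

The two operations satisfy an exchange law. For matrices acting on disjoint variables it reads

$$(A\otimes B)(C\otimes D)=AC\otimes BD, \tag{1}$$

and in this form it also holds for signed matrices.

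**Definition III.2 (Cuts and bridges).** Let $X$ be a Markov chain, not necessarily homogeneous, with marginals $\pi_t$. A *cut set* is a set $Z\subseteq\mathbb Z$, unbounded in both directions, such that the variables $(X_t)_{t\in Z}$ are independent. For consecutive $s<t$ in $Z$, the *bridge* $\beta_{s,t}$ is the kernel giving the law of $(X_s,\dots,X_t)$ conditional on $(X_s,X_t)$.

Neighboring bridges share only an input, so they can be composed in parallel. By the Markov property, the probability of a word stretching from one cut to another is the probability of its values at the cuts, multiplied by the bridge probabilities. Hence the law of $X$ is

$$\Big(\bigoplus_{t\in Z}\pi_t\Big)\odot\Big(\bigoplus_{s<t\text{ consecutive in }Z}\beta_{s,t}\Big). \tag{2}$$

**Lemma III.1 (Local sampling).** *Let $W$ be a finite-valued i.i.d. sequence. Suppose that, given $W$, the process $X$ is a finite-state Markov chain with marginals $\pi_t$, transition matrices $A_t$, and a cut set $Z$ with gaps at most $g$. If $([t\in Z],\pi_t,A_t)_t$ is a radius-$r$ factor of $W$, then $X$ has the law of a radius-$(r+g)$ factor of a finite-valued i.i.d. sequence.*

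*Proof.* Give each site two more independent uniform variables. A cut uses the first to sample from $\pi_t$, and the second to sample the bridge on its right. By (2), this produces the correct conditional law given $W$. Each output depends only on the data at sites between its two surrounding cuts. Only finitely many distributions are ever sampled, so each uniform variable can be replaced by its cell in a fixed finite partition of $[0,1]$. ∎

### C. Coins and markers

The next lemma confines every failure of symmetry breaking to a run of heads.

**Lemma III.2 (Coins and markers).** *Let $0<\varepsilon<1$ and $d\ge1$. There are a finite-valued i.i.d. sequence $W$, coins $c_t\in\{0,1\}$, and a set of* markers *in $\mathbb Z$ such that:*

1. *the coins are i.i.d. with $\Pr(c_t=1)=\varepsilon$;*
2. *distinct markers are more than $d$ apart;*
3. *every $t$ with $c_t=0$ is within distance $d$ of a marker.*

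*The coins and the indicator of the markers are factors of $W$ of radius $O(d^3+d\log^*(d/\varepsilon))$.*

*Proof sketch.* Give each site a random label from a large finite set. Force the coin to be 1 when the label repeats one of the previous $d$ labels. This event has small probability *conditional on the entire past*, so it can be padded to have conditional probability exactly $\varepsilon$. Nearby sites with coin 0 have distinct labels and can elect markers deterministically. See Appendix A. ∎

## IV. Finite-State Chains are Block Factors

Fix a stationary chain with $n\ge2$ states, transition matrix $P$ and stationary distribution $\pi$. We discard states of probability zero, and write $\Pi$ for the matrix all of whose rows equal $\pi$. By the Markov property, the chain is $k$-dependent exactly when $P^{k+1}=\Pi$. Assume this, and put $m=k+1$.

### A. A deterministic kernel inside the support

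**Lemma IV.1 (Steering).** *There are a state $a$, a map $\sigma$ on states, and $0<\varepsilon<1$ such that*

$$\sigma(a)=a,\qquad \sigma^m(x)=a,\qquad P(x,\sigma(x))\ge\varepsilon\quad\text{for all }x.$$

*One can take $\log(1/\varepsilon)=O(mn\log(mn))$.*

*Proof sketch.* The eigenvalues of $P$ are $1,0,\dots,0$, so its trace is 1 and some $a$ has $P(a,a)>0$. Since $P^m(x,a)=\pi(a)>0$, every state reaches $a$ within $m$ steps. Let $\sigma$ follow shortest paths. The bound on $\varepsilon$ is proved in Appendix B. ∎

Let $Q$ be the stochastic matrix of $\sigma$. The inclusion of supports in Lemma IV.1 lifts to a decomposition

$$P=\varepsilon Q+(1-\varepsilon)R,$$

where $R$ is also stochastic.

### B. The chain conditioned on the coins

Let $(c_t)$ be i.i.d. coins with $\Pr(c_t=1)=\varepsilon$. Call time $t$ *armed* if $c_{t-m}=\dots=c_{t-1}=1$. Define the transition from time $t$ to time $t+1$ by

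$$A_t=\begin{cases}P&\text{if $t$ is not armed},\\ Q&\text{if $t$ is armed and }c_t=1,\\ R&\text{if $t$ is armed and }c_t=0.\end{cases}$$

Whether $t$ is armed depends only on earlier coins. Therefore

$$\mathbb E[A_t\mid (c_s)_{s<t}]=P. \tag{3}$$

**Lemma IV.2 (Forgetting).** *For every sequence of coins and every $t$, the product $A_t\cdots A_{t+3m-1}$ has identical rows.*

*Proof.* Suppose $c_s=0$ for some $t\le s<t+2m$. Then the times $s+1,\dots,s+m$ are not armed, and the product contains the factor $P^m=\Pi$. If there is no such $s$, then $A_{t+m}=\dots=A_{t+2m-1}=Q$, and the product contains $Q^m$. Both factors have identical rows. This property survives multiplication by stochastic matrices on either side. ∎

Let $\pi_t$ be the common row of $A_{t-3m}\cdots A_{t-1}$. Computing $A_{t-3m}\cdots A_t$ in two ways gives $\pi_tA_t=\pi_{t+1}$. For each coin sequence $c$ there is therefore a Markov chain with marginals $\pi_t$ and transitions $A_t$. Call its law $\lambda_c$.

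**Lemma IV.3 (Exactness).** *The average of $\lambda_c$ over the coins is the law of the original chain.*

*Proof.* Under $\lambda_c$, the word $x_s\cdots x_t$ has probability

$$\pi_s(x_s)\prod_{u=s}^{t-1}A_u(x_u,x_{u+1}).$$

The vector $\pi_s$ depends only on coins before time $s$, and $A_u$ only on coins up to time $u$. Apply (3) to the factors from last to first. The expectation is $\mathbb E[\pi_s(x_s)]\prod_uP(x_u,x_{u+1})$. The same argument shows that $\mathbb E[\pi_s]$ is a row of $P^{3m}$, which is $\pi$. ∎

### C. The main theorem

**Theorem IV.4.** *For a stationary Markov chain with $n\ge2$ states, all of positive probability, the following are equivalent:*

1. *the chain is a block factor;*
2. *the chain is finitely dependent;*
3. *its transition matrix has characteristic polynomial $z^{n-1}(z-1)$.*

*If the chain is $k$-dependent, it has the law of a factor of radius at most $C_k\log^*n$ of a finite-valued i.i.d. sequence, where $C_k$ depends only on $k$.*

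*Proof.* We have already seen that (1) implies (2). Since $P\Pi=\Pi P=\Pi$, we have $P^m-\Pi=(P-\Pi)^m$. The spectrum of $P-\Pi$ is that of $P$ with one eigenvalue 1 replaced by 0. Hence (2) and (3) both say that $P-\Pi$ is nilpotent.

Now assume $P^m=\Pi$. Take $\varepsilon$ from Lemma IV.1, and apply Lemma III.2 with $d=3m$. Given the resulting sequence $W$, let $X$ have law $\lambda_c$. By Lemma IV.3, the unconditional law of $X$ is that of the given chain.

Call $t$ *forced* if $c_{t-2m}=\dots=c_{t-1}=1$. In that case $A_{t-m}=\dots=A_{t-1}=Q$, so $X_t=a$ almost surely under $\lambda_c$. Let $Z$ consist of the markers and the forced sites. We check the hypotheses of Lemma III.1.

- *The gaps of $Z$ are bounded.* If $t$ is not forced, some $s\in[t-2m,t-1]$ has $c_s=0$. Then there is a marker within distance $5m$ of $t$. So the gaps are at most $10m+1$.
- *$Z$ is a cut set for $\lambda_c$.* Consecutive markers $s<t$ are more than $3m$ apart. By Lemma IV.2 and the Markov property, $X_t$ is independent of $(X_u)_{u\le s}$. The values at the markers are thus mutually independent. The values at forced sites are constant, so including them preserves independence.
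- *The data are local.* The matrix $A_t$, the vector $\pi_t$, and whether $t$ is forced all depend only on $c_{t-4m},\dots,c_t$.

Lemma III.1 now shows that $X$ is a block factor of radius $O(m^3+m\log^*(3m/\varepsilon))$. By the bound on $\varepsilon$, this is at most $C_k\log^*n$. ∎

**Corollary IV.5.** *A process has the law of a finite-radius factor of a finite-valued i.i.d. sequence if and only if it has the law of a sitewise function of a finitely dependent finite-state Markov chain. In particular, finitely dependent finite-state Markov chains of any order are block factors.*

*Proof.* The windows $(W_{t-r},\dots,W_{t+r})$ of an i.i.d. sequence form a finitely dependent Markov chain. The converse is Theorem IV.4. For a chain of higher order, apply that theorem to its windows. ∎

## V. Application: Markov Colorings and a Lower Bound

We now show that the radius in Theorem IV.4 has to grow with $n$. Write $\mathbb 1$ for an all-ones matrix.

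### A. Square-zero kernels

**Lemma V.1.** *Let $J\ge1$ and $\Omega=\{\pm1\}^{J+1}$. There are $\Omega\times\Omega$ matrices $N_1,\dots,N_{10}$, with zero diagonal and entries in $\{0,\pm1\}$, such that*

$$N_i^2=0\quad\text{for all }i,\qquad \sum_iN_i=\mathbb 1-I.$$

*Proof sketch.* We write a telescoping sum over the levels of a binary tree, and split each term into four square-zero matrices. Levels at least two apart annihilate each other, so the pieces can be grouped by the parity of their level. Two further matrices handle the last level. See Appendix C. ∎

### B. Almost proper colorings

**Theorem V.2.** *For every $J\ge1$ there is a 1-dependent stationary Markov chain with $n=81\cdot2^{J+1}$ states, and a coloring of its states with 81 colors, such that adjacent sites have the same color with probability $1/n$.*

*Proof.* The colors are the points of $\mathbb F_9^2$. Let $\ell_1,\dots,\ell_{10}$ be the lines through the origin, and define

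$$\varphi_i(v,v')=\begin{cases}1&\text{if }v-v'\in\ell_i,\\ -1/8&\text{otherwise.}\end{cases}$$

Each $\varphi_i$ has zero row and column sums. For $i\ne j$, the cosets of a uniform point modulo $\ell_i$ and modulo $\ell_j$ are independent, so $\varphi_i\varphi_j=0$. On the state space $\mathbb F_9^2\times\Omega$, put

$$K=\mathbb 1-\sum_{i=1}^{10}\varphi_i\otimes N_i,\qquad P=K/n. \tag{4}$$

Two distinct colors differ by a point of exactly one line $\ell_i$. Lemma V.1 therefore gives

$$K\big((v,u),(v',u')\big)=\begin{cases}[u=u']&\text{if }v=v',\\ 1&\text{if }v\ne v',\ u=u',\\ \frac98\big(1-N_i(u,u')\big)&\text{if }0\ne v-v'\in\ell_i,\ u\ne u'.\end{cases} \tag{5}$$

All these entries are nonnegative. All row and column sums of $K$ equal $n$, so $P$ is stochastic with uniform stationary distribution.

By the exchange law (1),

$$(\varphi_i\otimes N_i)(\varphi_j\otimes N_j)=\varphi_i\varphi_j\otimes N_iN_j.$$

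The first factor vanishes if $i\ne j$, and the second if $i=j$. The products of $\varphi_i\otimes N_i$ with $\mathbb 1$ vanish too. Hence $P^2=\mathbb 1/n$, and the chain is 1-dependent.

Finally, by (5), the only transitions that preserve the color are the loops, each of probability $1/n$. ∎

We combine this with a standard Ramsey bound, versions of which appear in [9], [12]. Appendix C includes the proof.

**Lemma V.3.** *If $Y$ is a radius-$r$ factor of an i.i.d. sequence and takes at most 81 values, then $\delta=\Pr(Y_0=Y_1)$ is positive and $\log^*(1/\delta)\le2r+6$.*

**Corollary V.4.** *Every representation of the chain in Theorem V.2 as a block factor has radius at least $(\log^*n-6)/2$. For each fixed $k\ge1$, the worst-case radius over $k$-dependent chains with at most $n$ states is therefore $\Theta(\log^*n)$.*

*Proof.* Apply Lemma V.3 to the colors. The upper bound is Theorem IV.4. ∎

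### C. A proper Markov coloring

A *finitary factor* of an i.i.d. sequence may inspect a random but almost surely finite distance $\rho$, called its coding radius. Holroyd, Schramm and Wilson [9, Theorem 1] proved two bounds for proper colorings of $\mathbb Z$. Some finitary 3-coloring satisfies $\Pr(\rho>r)<1/\mathrm{tower}(cr)$ with $c>0$. Every finitary $q$-coloring satisfies $\Pr(\rho>r)>1/\mathrm{tower}(C_qr)$. Here $\mathrm{tower}(r)$ denotes a tower of $\lfloor r\rfloor$ exponentials.

**Theorem V.5.** *There is a 1-dependent stationary Markov chain on $\mathbb F_9^2\times\{\pm1\}^{\mathbb N}$, with bounded transition density, whose first coordinate is almost surely a proper coloring of $\mathbb Z$. This chain is not a block factor. It is a finitary factor with $\Pr(\rho>r)\le1/\mathrm{tower}(c'r)$ for some $c'>0$ and all large $r$.*

*Proof sketch.* Let $J\to\infty$ in (4). For the last claim, use the local maxima of the 3-coloring of [9] as cuts in (2). See Appendix C. ∎

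By the lower bound just quoted, this tail is optimal up to the constant $c'$.

## VI. Application: Hidden Markov Processes with Noise

A *hidden Markov process* on a finite alphabet is given by nonnegative square matrices $M(b)$, one for each letter $b$. Their sum $T$ is stochastic and has a stationary distribution $\pi$, which we may take to be positive. A word $w=w_1\cdots w_l$ has probability $\pi M(w)\mathbf 1$, where $M(w)=M(w_1)\cdots M(w_l)$ and $\mathbf 1$ is the all-ones column.

**Definition VI.1 (Blind letter).** A letter $a$ is *blind* if $M(a)\ge\varepsilon_0T$ entrywise for some $\varepsilon_0>0$. In other words, every hidden transition can emit $a$.

**Theorem VI.1.** *Every finitely dependent hidden Markov process with a blind letter is a block factor.*

*Proof sketch.* Let $\Pi=\mathbf 1\pi$. For large $l$, finite dependence makes the signed kernel $T^l-\Pi$ invisible in all word probabilities. We subtract multiples of it from the matrices of long words, until those matrices sum to exactly $\Pi$. The blind letter supplies enough mass to keep them nonnegative. Hidden states at the ends of long blocks can then be drawn independently, as in (2). Where markers are missing, the coins of Lemma III.2 overwrite the output with the blind letter. See Appendix D. ∎

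**Corollary VI.2.** *Take any finitely dependent hidden Markov process and any $\eta>0$. Independently at each site, with probability $\eta$, replace the letter by a uniformly random one. The result is a block factor.*

*Proof.* The result is finitely dependent and hidden Markov, and every letter is blind. ∎

Some hypothesis is needed in Theorem VI.1, by the example of [6].

## VII. Related Work

***Finitely dependent Markov chains.*** The closest work is that of Aaronson, Gilat and Keane [1], which settles the question for 1-dependent chains with at most four states. Matúš gave a simpler proof of their five-state obstruction [13] and studied how many states a $k$-dependent chain needs [14]. Theorem IV.4 covers all $k$ and all finite state spaces. Corollary V.4 extends the obstruction from windows of two sites to windows of every fixed size.

***Finitely dependent colorings.*** Holroyd and Liggett [8] constructed the first such colorings. Their paper also contains Schramm's theorem that none is a function of a finite-state Markov chain. We borrow the use of the trace in Lemma IV.1 from that argument. Holroyd, Hutchcroft and Levy [7] obtained finitely dependent colorings whose coding radius has exponential tails, the best tails we know of before Theorem V.5. Spinka [17] proved that all finitely dependent processes on $\mathbb Z$ are finitary factors, which gives no bound on the radius.

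***Markers and symmetry breaking.*** Markers that fail only near periodic stretches go back to Krieger [11], and Boyle [4] used them to build factor maps. In distributed computing, a loop is what makes a local constraint on directed cycles solvable in constant time [5]. Those results produce some legal output, whereas we must produce a prescribed law exactly. Our radius bound uses Linial's color reduction [12].

***Decompositions of kernels.*** Factorization (2) is an iterated form of the description of conditional independence in [3]. We use its kernel notation, and not its proof system. Splitting a transition with a coin is a classical technique, due to Nummelin [15] among others. Pearcy and Topping [16] showed that every bounded operator on an infinite-dimensional Hilbert space is a sum of five square-zero operators. Lemma V.1 is a related statement with entrywise bounds, which are what make (4) nonnegative.

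## VIII. Discussion and Future Directions

For finite-state Markov chains, finite dependence is equivalent to exact local sampling, and $\log^*n$ is the right order for the radius. Three questions remain.

***Countable state spaces.*** The equivalence holds for finite state spaces and fails for an uncountable one. We do not know what happens in between.

***Hidden Markov processes.*** Corollary IV.5 and Theorem VI.1 give sufficient conditions for being a block factor. We do not have a characterization.

***Higher dimensions.*** Our steering is sequential, and each episode ends at a single site. In $\mathbb Z^d$ a failure region has an extended boundary, along which compensation could carry information. Our proof therefore does not cover finitely dependent Markov random fields.

## References

[1] J. Aaronson, D. Gilat, M. Keane. On the structure of 1-dependent Markov chains. *J. Theoret. Probab.* 5, 1992.

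[2] J. Aaronson, D. Gilat, M. Keane, V. de Valk. An algebraic construction of a class of one-dependent processes. *Ann. Probab.* 17, 1989.

[3] J. Bao, S. Docherty, J. Hsu, A. Silva. A bunched logic for conditional independence. *LICS*, 2021.

[4] M. Boyle. Lower entropy factors of sofic systems. *Ergodic Theory Dynam. Systems* 3, 1983.

[5] S. Brandt et al. LCL problems on grids. *PODC*, 2017.

[6] R. Burton, M. Goulet, R. Meester. On 1-dependent processes and $k$-block factors. *Ann. Probab.* 21, 1993.

[7] A. Holroyd, T. Hutchcroft, A. Levy. Mallows permutations and finite dependence. *Ann. Probab.* 48, 2020.

[8] A. Holroyd, T. Liggett. Finitely dependent coloring. *Forum Math. Pi* 4, 2016.

[9] A. Holroyd, O. Schramm, D. Wilson. Finitary coloring. *Ann. Probab.* 45, 2017.

[10] I. Ibragimov, Yu. Linnik. *Independent and Stationary Sequences of Random Variables.* Wolters-Noordhoff, 1971.

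[11] W. Krieger. On the subsystems of topological Markov chains. *Ergodic Theory Dynam. Systems* 2, 1982.

[12] N. Linial. Locality in distributed graph algorithms. *SIAM J. Comput.* 21, 1992.

[13] F. Matúš. On two-block-factor sequences and one-dependence. *Proc. Amer. Math. Soc.* 124, 1996.

[14] F. Matúš. Combining $m$-dependence with Markovness. *Ann. Inst. H. Poincaré Probab. Statist.* 34, 1998.

[15] E. Nummelin. A splitting technique for Harris recurrent Markov chains. *Z. Wahrsch. Verw. Gebiete* 43, 1978.

[16] C. Pearcy, D. Topping. Sums of small numbers of idempotents. *Michigan Math. J.* 14, 1967.

[17] Y. Spinka. Finitely dependent processes are finitary. *Ann. Probab.* 48, 2020.

## Appendix

### A. Section III, coins and markers: omitted proof

*Proof of Lemma III.2.* Put $N=\lceil d/\varepsilon\rceil$. Let $U_t$ be uniform on $\{1,\dots,N\}$ and $V_t$ uniform on $[0,1]$, all independent. Write

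$$S_t=\{U_{t-d},\dots,U_{t-1}\},\qquad q_t=|S_t|/N\le\varepsilon.$$

Set $c_t=1$ if $U_t\in S_t$ or $V_t<(\varepsilon-q_t)/(1-q_t)$, and $c_t=0$ otherwise. Given $(U_s,V_s)_{s<t}$, the probability that $c_t=1$ is

$$q_t+(1-q_t)\frac{\varepsilon-q_t}{1-q_t}=\varepsilon.$$

Earlier coins are functions of these variables, so the coins are i.i.d. Each $V_t$ is compared with only finitely many thresholds, so we can replace it by a finite-valued variable. Put $W_t=(U_t,V_t)$.

Form a graph on $\{t:c_t=0\}$ by joining distinct sites at distance at most $d$. Its degree is at most $2d$. If $s<t$ are adjacent, then $U_s\in S_t$ and $U_t\notin S_t$. So $U$ is a proper coloring of this graph.

Process the colors in increasing order, marking each vertex that has no marked neighbor. This gives a maximal independent set, which is statements (2) and (3). It takes $N$ rounds of radius $d$, which already suffices for the qualitative results.

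For the stated radius, first apply Linial's algorithm [12]. It converts a proper $N$-coloring of a graph of degree at most $\Delta$ into a proper $O(\Delta^2)$-coloring in $O(\log^*N)$ rounds. In each round, a vertex applies a fixed function to its own color and its neighbors' colors, so the algorithm commutes with translations. Marking then takes $O(d^2)$ further rounds. ∎

### B. Section IV, steering: omitted proof

*Proof of Lemma IV.1.* Put $\theta=(4n)^{-m}/(2mn)$. List the states in decreasing order of $\pi$. Let $H$ be the initial segment ending just before the first drop by a factor smaller than $\theta$, or the whole list if there is no such drop. Then $\pi(x)\ge\theta^n/n$ on $H$.

For $x\in H$ and $y\notin H$, stationarity gives $P(x,y)\le\pi(y)/\pi(x)<\theta$. The chain therefore leaves $H$ with probability at most $n\theta$ per step. Redirect this mass to one fixed state of $H$, obtaining a stochastic matrix $B$ on $H$.

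Couple the two chains until the first exit from $H$. This shows that every row of $B^m$ is within total variation distance $mn\theta$ of $\pi$. Hence every complex row vector $v$ on $H$ with zero sum satisfies

$$\|vB^m\|_1\le2mn\theta\,\|v\|_1=(4n)^{-m}\|v\|_1.$$

Apart from one eigenvalue 1, all eigenvalues of $B$ thus have modulus at most $1/(4n)$, and $\operatorname{tr}B\ge3/4$. The redirection added at most $n\theta\le1/4$ to the trace. So some $a\in H$ has $P(a,a)\ge1/(2n)$.

Put $\varepsilon=\theta^n/n^m$, which is at most $1/(2n)$. For each $x$, the entry $P^m(x,a)=\pi(a)$ is a sum over $n^{m-1}$ paths. One of them has probability at least $\varepsilon$, and so does each of its transitions. In the graph of transitions of probability at least $\varepsilon$, every state is therefore within distance $m$ of $a$. Set $\sigma(a)=a$. For $x\ne a$, let $\sigma(x)$ be the next state on a shortest path to $a$ in this graph. ∎

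### C. Section V, colorings: omitted proofs

*Proof of Lemma V.1.* Write $u=(u_0,\dots,u_J)$, and define

$$E_j(u,u')=[u_i=u'_i\text{ for all }i<j],\qquad T_j(u,u')=E_j(u,u')\,u_ju'_j.$$

For $0\le j<J$, $e\in\{0,1\}$ and $s\in\{\pm1\}$, put $\gamma_{j,e}(u)=u_j^{\,e}u_{j+1}$ and

$$B_{j,e,s}(u,u')=\tfrac14E_j(u,u')\big(u_j+s\gamma_{j,e}(u)\big)\big(u'_j-s\gamma_{j,e}(u')\big).$$

These matrices have entries in $\{0,\pm1\}$. For each parity $p$ and each $e,s$, let $B^{p,e,s}$ be the sum of the $B_{j,e,s}$ with $j\equiv p\pmod 2$. This gives eight matrices. The remaining two are

$$F_s(u,u')=-E_J(u,u')\,[u_J=s,\ u'_J=-s].$$

*Entries.* The entry $B_{j,e,s}(u,u')$ vanishes unless $u$ and $u'$ agree at all positions below $j$. If they also agree at $j$ and $j+1$, the two brackets multiply to $u_j^2-\gamma_{j,e}(u)^2=0$. So the diagonal vanishes. If $u,u'$ first differ at position $i$, only $j=i-1$ and $j=i$ can contribute. These have different parities, so $B^{p,e,s}$ has entries in $\{0,\pm1\}$.

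*Squares.* Consider $\sum_wB_{j,e,s}(u,w)B_{l,e,s}(w,u')$.

- If $j=l$, every term contains $w_j^2-\gamma_{j,e}(w)^2=0$.
- If $l\ge j+2$, the first factor depends only on coordinates of $w$ below $l$. The second sums to zero over $(w_l,w_{l+1})$.
- The case $j\ge l+2$ is symmetric.

Hence $(B^{p,e,s})^2=0$. Also $F_s^2=0$, since the middle index would need both $w_J=-s$ and $w_J=s$.

*Sum.* We have

$$\sum_{e,s}B_{j,e,s}(u,u')=E_j(u,u')\Big(u_ju'_j-\tfrac{1+u_ju'_j}{2}\,u_{j+1}u'_{j+1}\Big)=(T_j-T_{j+1})(u,u').$$

Moreover $F_1+F_{-1}=T_J-I$. The ten matrices therefore sum to $T_0-I$.

Finally, conjugate each of them by the diagonal matrix with entries $u_0$. This preserves the properties above and turns $T_0-I$ into $\mathbb 1-I$. ∎

*Proof of Lemma V.3.* Let $\tau_0(q)=q$ and $\tau_{i+1}(q)=2^{\tau_i(q)}$. Call a coloring of the increasing $w$-tuples from $\{1,\dots,t\}$ *proper* if $(i_1,\dots,i_w)$ and $(i_2,\dots,i_{w+1})$ have different colors whenever $i_1<\dots<i_{w+1}$.

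We claim that a proper $q$-coloring requires $t\le\tau_{w-1}(q)$. This is clear for $w=1$. For $w>1$, color each $(w-1)$-tuple by the set of colors of its extensions on the right. The color of $(i_1,\dots,i_w)$ lies in the set of $(i_1,\dots,i_{w-1})$ but not in that of $(i_2,\dots,i_w)$. So the new coloring is proper with $2^q$ colors, and the claim follows by induction.

Now take $w=2r+1$ and $t=\tau_{w-1}(81)+1$. Draw i.i.d. source variables $W_1,\dots,W_t$, and color each tuple by applying the local rule to the corresponding variables. Some increasing $(w+1)$-tuple must violate properness, and each does so with probability $\delta$. Therefore

$$1/\delta\le t^{w+1}\le\tau_{w+1}(81).$$

Since $\log^*81=4$, we get $\log^*(1/\delta)\le w+5=2r+6$. ∎

*Proof of Theorem V.5.* Give $\{\pm1\}^{\mathbb N}$ the fair product measure, and compose kernels by integration. Define $B^{p,e,s}$ as above, now summing over all $j\equiv p\pmod 2$, and replace both $F_s$ by zero.

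The partial sums are bounded by 1 and converge pointwise, so the limits still square to zero. For $u\ne u'$ we have $T_j(u,u')=0$ for all large $j$. After conjugation by $u_0$, the ten kernels thus sum to $[u\ne u']$.

Define $K$ by (4), now as a density with respect to the uniform measure on $\mathbb F_9^2\times\{\pm1\}^{\mathbb N}$. Formula (5) and the calculations in the proof of Theorem V.2 are unchanged. So $0\le K\le9/4$, the uniform measure is stationary, and the two-step density is identically 1. The chain is therefore 1-dependent. Adjacent colors can agree only if $u=u'$, which has probability zero. By Lemma V.3, the chain is not a block factor.

For the finitary representation, take the 3-coloring of [9], independent of the chain. Let $Z$ be the set of sites whose color exceeds both neighboring colors. Its gaps lie between 2 and 4, so it is a cut set. Sample the chain through (2), using fresh uniform variables. A bridge has density equal to the product of the values of $K$ along it.

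The output at 0 is determined by the 3-coloring and the fresh variables on $[-5,5]$. A union bound gives $\Pr(\rho>r)\le11/\mathrm{tower}(c(r-5))$ for $r\ge5$, which implies the claim. ∎

### D. Section VI, hidden Markov processes: omitted proof

*Proof of Theorem VI.1.* Let $X$ be $k$-dependent with $k\ge1$, and let $a$ be blind. Put $\varepsilon=\varepsilon_0/2$ and

$$\widetilde M(b)=\frac{M(b)-\varepsilon[b=a]T}{1-\varepsilon}.$$

These matrices are nonnegative, sum to $T$, and satisfy $\widetilde M(a)\ge\varepsilon T$. Let $Y$ be the process they define. Then $X$ has the law of $Y$ with each letter independently overwritten by $a$ with probability $\varepsilon$.

*Invisible kernels.* Let $\mathcal A$ be the unital algebra generated by $\Pi$ and the matrices $M(b)$. It contains every $\widetilde M(b)$. The set

$$\mathcal N=\{A\in\mathcal A:\ \pi BAC\mathbf 1=0\text{ for all }B,C\in\mathcal A\}$$

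is a two-sided ideal, and we write $\equiv$ for congruence modulo $\mathcal N$.

Put $D_l=T^l-\Pi$. For $l\ge k$, the $k$-dependence of $X$ says that $\pi M(u)D_lM(v)\mathbf 1=0$ for all words $u,v$. Since $\Pi=\mathbf 1\pi$, the vectors $\pi M(u)$ span $\pi\mathcal A$, and the vectors $M(v)\mathbf 1$ span $\mathcal A\mathbf 1$. Hence $D_l\in\mathcal N$ for $l\ge k$. In particular, $Y$ is $k$-dependent too.

*Cancelling the memory.* For words $w$ of length $k$, put

$$M^\sharp(w)=\widetilde M(w)-\varepsilon^k[w=a^k]D_k.$$

Then $M^\sharp(w)\equiv\widetilde M(w)$, all these matrices are nonnegative, and $M^\sharp(a^k)\ge\varepsilon^k\Pi$. Their sum is $\Pi+\theta D_k$, where $\theta=1-\varepsilon^k$.

Choose $j_0\ge2$ with $\theta^{j_0}\le\varepsilon^{2k}\min_s\pi(s)$, and set $L=kj_0$. Let $l\ge L$ and $j=\lfloor l/k\rfloor$. Split each word $y$ of length $l$ as $y_1\cdots y_{j-1}\,z\,y_j$, where every $y_i$ has length $k$, and define

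$$F(y)=M^\sharp(y_1)\cdots M^\sharp(y_{j-1})\,\widetilde M(z)\,M^\sharp(y_j).$$

Then $F(y)\ge0$, $F(y)\equiv\widetilde M(y)$, and $\sum_yF(y)=\Pi+\theta^jD_l$.

Define a probability distribution $\nu$ on words of length $l$ by $\nu(a^kwa^k)=\pi\widetilde M(w)\mathbf 1$, and $\nu=0$ on all other words. Bounding the first and last factors of $F(a^kwa^k)$ below by $\varepsilon^k\Pi$ gives

$$F(y)\ge\varepsilon^{2k}\nu(y)\,\Pi\qquad\text{for all }y.$$

The entries of $D_l$ are at most 1. By the choice of $j_0$, the matrices $G(y)=F(y)-\theta^j\nu(y)D_l$ therefore satisfy

$$G(y)\ge0,\qquad G(y)\equiv\widetilde M(y),\qquad\sum_{|y|=l}G(y)=\Pi.$$

It follows that $\kappa_l(y\mid s,s')=G(y)_{s,s'}/\pi(s')$ is a probability kernel.

Consider consecutive blocks, each of length at least $L$. Draw independent $\pi$-distributed states at their endpoints, and fill the blocks in parallel using these kernels. The blocks contain the words $w_1,\dots,w_h$ with probability

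$$\pi G(w_1)\cdots G(w_h)\mathbf 1=\pi\widetilde M(w_1\cdots w_h)\mathbf 1. \tag{6}$$

This is their probability under $Y$.

*Choosing the blocks.* Apply Lemma III.2 with this $\varepsilon$ and $d=L$. The markers are almost surely unbounded in both directions. Let $s<t$ be consecutive markers.

- If $t-s\le3L$, make $[s,t)$ a block.
- Otherwise, make $[s,s+L+1)$ and $[t-L,t)$ blocks, and call the interval between them a *hole*.

All blocks have length between $L$ and $3L$. A hole has at least $L\ge k$ sites. Each of them is more than $L$ from every marker, and so has coin 1.

Fill the blocks as above, with fresh randomness. At site $t$, output $a$ if $c_t=1$, and otherwise output the sampled letter. The block containing a site, if there is one, is determined by the markers within bounded distance. So the output is a block factor.

It remains to identify its law. Condition on $W$. By (6), each maximal sequence of adjacent blocks carries the law of $Y$. Sequences separated by a hole are sampled independently, and they are also independent under $Y$, by $k$-dependence. All letters in holes are overwritten. Thus the conditional law of the output is that of $Y$ overwritten by $a$ on $\{t:c_t=1\}$. The coins are i.i.d. with parameter $\varepsilon$, so averaging over $W$ gives the law of $X$. ∎
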